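\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{defi}[theorem]{Definition}
\newtheorem{hyp}{Hypothesis}
\DeclareMathOperator{\meas}{meas}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\im}{Im}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\CC}{\mathbb C}
\newcommand{\I}{\mathcal I}
\newcommand{\e}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\f}{\varphi}
\newcommand{\ii}{{\rm i}}
\newcommand{\one}{\mathbf 1}
\newcommand{\nn}[1]{|\!|\!|#1|\!|\!|}

\begin{document}

\title{\bf Periodic solutions for NLW and NLS on all compact surfaces\\ and a counterexample in higher dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
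\maketitle

\begin{abstract}
We prove that forced NLW and NLS equations on {\it any} compact Riemannian surface have small periodic solutions, for a set of frequencies of asymptotically full measure. The only spectral information used is Weyl's upper bound. We then show that the corresponding statement on arbitrary compact manifolds is false, both for periodic and for quasi-periodic solutions. In every dimension at least $7$ we construct a compact manifold and smooth forced equations which have no bounded solution, for any size of the perturbation and any frequency in a prescribed interval. This answers a question of Berti, Corsi and Procesi. The first result relies on a multiscale analysis without separation of the singular sites, the second on adiabatic transport on a nilmanifold.
\end{abstract}

\tableofcontents

\section{Introduction}

In more than one space dimension, the constructions of periodic and quasi-periodic solutions of Hamiltonian PDEs for large sets of frequencies depend on a precise description of the spectrum of the Laplacian. In this paper we study what remains true without such a description. We consider the forced nonlinear wave equation (NLW)
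\begin{equation}\label{nlw}
u_{tt}-\Delta u+mu=\e f(\omega t,x,u),\qquad x\in M,
\end{equation}
and the nonlinear Schr\"odinger equation (NLS)
\begin{equation}\label{nls}
\ii u_t-\Delta u+mu=\e f(\omega t,x,u),\qquad x\in M,
\end{equation}
on a smooth compact Riemannian manifold $M$ without boundary. Here $m>0$ and $\omega\in\R^d$. For NLW we take $f\in C^q(\T^d\times M\times\R;\R)$, where $\T:=\R/2\pi\Z$. For NLS we take $f\in C^q(\T^d\times M\times\CC;\CC)$ in the real sense, of the Hamiltonian form $f=\partial_{\bar u}H$ with $H$ real.

Berti, Corsi and Procesi \cite[Theorem 1.1]{BCP} treated the manifolds which are homogeneous under a compact Lie group. For $\omega=\la\bar\omega$, with $\bar\omega$ Diophantine, they obtained small quasi-periodic solutions for all $\la$ in a set $\mathcal C_\e\subset[1/2,3/2]$ whose measure tends to $1$ as $\e\to0$. They raised the question of whether this holds on every compact Riemannian manifold, and noted that it was open even for $d=1$.

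For $d=1$ we write $\omega=\la$ and let $\la$ vary in a fixed compact interval $\I\subset(0,\infty)$. Periodic solutions correspond to solutions $u(\f,x)$ on $\T\times M$ of
\begin{equation}\label{per}
\mathcal Du-\Delta u+mu=\e f(\f,x,u),\qquad
\mathcal D:=\la^2\partial_\f^2\ \text{(NLW)},\quad \mathcal D:=\ii\la\partial_\f\ \text{(NLS)}.
\end{equation}
Our first result removes every geometric assumption in dimension two.

\begin{theorem}\label{surfaces}
Let $M$ be {\rm any} compact Riemannian surface. There are absolute constants $s_1\ge2$ and $q$ such that, for each $f\in C^q$ and all small $\e>0$, there exist a map
$$
u_\e\in C^1\big(\I,H^{s_1}(\T,H^2(M))\big),\qquad \|u_\e\|_{C^1}\to0\ \text{ as }\e\to0,
$$
and a closed set $\mathcal C_\e\subset\I$ with $\meas(\I\setminus\mathcal C_\e)\le C/|\log\e|$, such that $u_\e(\la)$ solves \eqref{per} for every $\la\in\mathcal C_\e$. If $f\in C^\infty$, these solutions belong to $C^\infty(\T\times M)$.
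\end{theorem}

Our second result gives a negative answer to the general question.

\begin{theorem}\label{counter}
There is a compact nilmanifold $M=X$ of dimension $7$, with a left-invariant metric, having the following property. For each of the equations \eqref{nlw}, \eqref{nls} there are $V,h\in C^\infty(\T\times M)$, with $V$ real and, for NLW, $h$ real, such that if
$$
f(\f,x,u)=V(\f,x)u+h(\f,x),
$$
then for {\rm all} $\e>0$, $m>0$ and $\la\in\I$ equation \eqref{per} has no solution in $L^2(\T\times M)$. Moreover the evolution equation has no solution in $L^\infty((0,\infty),L^2(M))$.

The same holds, for a suitable smooth metric, on the product of $X$ with any compact manifold, and on every compact manifold of dimension at least $15$.
\end{theorem}

Solutions are meant here in the sense of distributions. Theorem \ref{counter} covers any number of frequencies. Indeed, let $f$ depend only on the angle $\pm\f_1$, with the sign of $\bar\omega_1$. A solution in $L^2(\T^d\times M)$, averaged over the other angles, would solve \eqref{per}. Thus the set $\mathcal C_\e$ of \cite{BCP} is {\it empty} for every $\e>0$. There is no topological condition which prevents this in high dimension, since it happens for some metrics on spheres and tori. We do not decide the periodic problem in dimensions $3$ to $6$, nor the problem with $d\ge2$ in dimensions $2$ to $6$.

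Let us describe the earlier work. On higher dimensional tori, periodic and quasi-periodic solutions were found by Bourgain \cite{B1,B2} and, in Sobolev regularity, by Berti and Bolle \cite{BB0,BB1,BB2}. Periodic solutions were obtained for NLW on Zoll manifolds by Berti, Bolle and Procesi \cite{BBP}, and for both equations on compact Lie groups and homogeneous spaces by Berti and Procesi \cite{BP}. After \cite{BCP}, Berti and Maspero \cite{BM} treated all flat tori and removed there the quadratic Diophantine condition for NLW. KAM results on certain Lie groups and on spheres are in \cite{CHP,GP}. All these papers use that the eigenvalues, or the sites carrying small divisors, split into well separated clusters. No such property is known for a general metric. On arbitrary compact manifolds, Bambusi, Bernier, Gr\'ebert and Imekraz \cite{BBGI} proved almost global existence of small solutions, which concerns long but finite times. In the direction of instability, Delort \cite{De} and Maspero \cite{Ma} produced growth of Sobolev norms by driving operators with (asymptotically) constant spectral gaps at a resonant frequency. In Theorem \ref{counter} no tuning of the frequency is needed.
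\\[2mm]
{\it The ideas of the proofs.} By ellipticity, regularity in time implies regularity in space. So we regard the linearised operator as a matrix indexed only by the time frequency $l\in\Z$. On a surface the eigenvalues of $-\Delta$ have bounded mean density, hence most sites $l$ are regular. The singular ones may still have positive density, and we do not try to separate them. Since $\Z$ is one-dimensional, it suffices to find a few sites, called {\it barriers}, through which the inverse transmits very little. A multiscale induction, in the tradition of \cite{FS,GK,BB1}, produces barriers in each block $l\sim R$ with not too many resonances. An estimate of Wegner type \cite{We} shows that a given block qualifies for at least half of the parameters. Blocks of very different sizes depend on $\la$ at different resolutions, and so behave like independent trials. This makes the exceptional sets summable along a Nash--Moser scheme, which we take from \cite{BBP,BCP}.

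In higher dimension the mean density of eigenvalues is unbounded. We choose $X$ so that its Laplacian contains, up to lower order terms, a copy of $-\partial_z^2+cz^{2/3}$, where $z$ modulo $1$ is a function on $X$. The force $z^{-1/3}$ tends to zero. Therefore a travelling potential $\e\cos(\nu z-\kappa\la t)$, however weak, carries its lowest Bloch band to $z=\infty$. This is the mechanism of the Thouless pump \cite{Th}. It yields approximate solutions with nonzero flux at infinity, and these obstruct solvability in $L^2$.

Section \ref{sec2} states two linear results. Section \ref{sec3} deduces Theorems \ref{surfaces} and \ref{counter} from them. The linear results are proved in Sections \ref{sec4} and \ref{sec5}.

\section{The linearised operators}\label{sec2}

\subsection{Operators on sequence spaces}

Let $A\ge m>0$ be a self-adjoint operator with compact resolvent on a Hilbert space $\mathcal H_0$. Let $\mu_j$ be its eigenvalues, repeated with multiplicity.

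\begin{hyp}\label{weyl} {\bf (Bounded mean density)}
$\#\{j:\mu_j\le E\}\le CE$ for all $E>0$.
\end{hyp}

We treat together the two cases
\begin{align*}
&p=2,\quad \mathcal H=\mathcal H_0,\quad D_l(\la)=A-\la^2l^2,\\
&p=1,\quad \mathcal H=\mathcal H_0^2,\quad D_l(\la)=\diag(A-\la l,A+\la l).
\end{align*}
For a sequence $u=(u_l)_{l\in\Z}$ in $\mathcal H$ and a Toeplitz operator $(Tu)_l=\sum_{l'}T_{l-l'}u_{l'}$ we set
$$
\|u\|_s^2:=\sum_l\langle l\rangle^{2s}\|u_l\|^2,\qquad |T|_s:=\sum_l\langle l\rangle^s\|T_l\|,\qquad\langle l\rangle:=\max(1,|l|).
$$
Norms without subscript are $L^2$-norms or the corresponding operator norms. Let $D:=\diag(D_l)$ and $L(\la):=D(\la)+T(\la)$. For $B\subset\Z$ we denote by $\one_B$ the projector on the sequences supported in $B$, and by $L_B$ the restriction of $\one_BL\one_B$ to such sequences. For $B=[-N,N]$ we write $\Pi_N$ and $L_N$. We set $\|L_B^{-1}\|=\infty$ when $L_B$ is not invertible.

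\subsection{Main linear results}

\begin{theorem}\label{tame} {\bf (Tame inverse)}
Assume Hypothesis \ref{weyl} and let $b:=1600$. There are $\e_*>0$ and $\bar N$ with the following property. Let $T(\la)$, $\la\in\I$, be a $C^1$ family of self-adjoint Toeplitz operators with $|T|_b+\|\partial_\la T\|\le\e_*$. Then for each $N\ge\bar N$ there is a closed set $\mathcal G_N\subset\I$, with $\meas(\I\setminus\mathcal G_N)\le C/\log N$, such that for all $\la\in\I$ with $\dist(\la,\mathcal G_N)\le2N^{-7}$ and all integers $s\ge1$
\begin{equation}\label{eq:tame}
\|AL_N^{-1}h\|_0\le CN^6\|h\|_0,\qquad
\|AL_N^{-1}h\|_s\le C(s)N^{13+s/10}\big(\|h\|_s+|T|_s\|h\|_0\big).
\end{equation}
The constants do not depend on $T$.
\end{theorem}

The second result concerns operators on $\T\times\R^3\times\R^{d'}$, $d'\ge0$, with variables $(\f,x,w)$. Put
\begin{equation}\label{xi}
\xi_0:=1,\qquad\xi_1:=x_1,\qquad\xi_2:=x_2-x_1^2,\qquad\xi_3:=x_3-3x_1x_2+x_1^3,
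\end{equation}
$$
U(x,w):=(1+|w|^2)^{-1}+(1+|w|^2)\xi_1^2+\xi_2^2+\xi_3^2,
$$
and, for integers $k\ge1$, $\kappa\ge3$ and for $\nu>0$,
$$
\mathcal L_k:=\mathcal D-\Delta_x-\Delta_w+k^2U+m-\e\cos(\nu x_3-\kappa\f).
$$

\begin{hyp}\label{speed} {\bf (Speed of the potential)}
$0<\kappa\la<\nu$ for NLW, and $\kappa\la>2\nu^2$ for NLS.
\end{hyp}

We fix a smooth function $0\le\chi\le1$, supported in $[-1/2,1/2]$ and equal to $1$ near $0$. Scalar products are linear in the first entry.

\begin{theorem}\label{wave} {\bf (Outgoing waves)}
Assume Hypothesis \ref{speed}. For all $\e,m>0$ and all integers $k,q\ge1$ there is a smooth function $v$, supported in $\{|w|\le1/2\}$ and with $\f$-frequencies in $-1+\kappa\Z$, such that $r:=\mathcal L_kv$ and $v^Z:=\chi(x_3/Z)v$, $Z\ge1$, satisfy:
\begin{itemize}
\item[(i)] $v^Z$ is a Schwartz function, and $(1+|x|)^q\partial^\alpha r\in L^2$ for $|\alpha|\le q$;
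\item[(ii)] $\|v^Z\|\le CZ^{1/2}$ and $\|\mathcal L_kv^Z-r\|\le CZ^{-1/3}$, with $C$ independent of $Z$;
\item[(iii)] $\im\langle r,v^Z\rangle\to1$ as $Z\to\infty$.
\end{itemize}
\end{theorem}

\section{Applications to NLW and NLS}\label{sec3}

\subsection{Proof of Theorem \ref{surfaces}}

On a surface, $A=-\Delta+m$ satisfies Hypothesis \ref{weyl} by Weyl's law. We write \eqref{per} as $F(u):=Du-\e f(u)=0$. For NLS we identify $u$ with the pair $(u,\bar u)$. Then $df(u)$ is the multiplication by a real function (NLW), or by a Hermitian matrix of second derivatives of $H$ (NLS). In both cases it is a self-adjoint Toeplitz operator. The operators $L_N$ below, and hence their inverses, preserve real functions, respectively pairs $(u,\bar u)$.

Let $X_s:=H^s(\T,H^2(M))$, with norm $\nn u_s:=\|Au\|_s$. Since $H^2(M)\subset L^\infty(M)$ is an algebra, the usual Moser estimates apply. The map $f$ is $C^2$ on $X_1$, with derivatives bounded on bounded sets. For integers $1\le s\le q-6$ and $\nn u_1,\nn h_1\le1$,
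\begin{equation}\label{moser}
\begin{gathered}
\nn{f(u)}_s\le C(s)(1+\nn u_s),\qquad |df(u)|_s\le C(s)(1+\nn u_{s+1}),\\
\nn{f(u+h)-f(u)-df(u)h}_s\le C(s)\big(\nn h_s\nn h_1+\nn u_s\nn h_1^2\big).
\end{gathered}
\end{equation}
We fix
$$
s_1:=b+1,\qquad S:=20000,\qquad q:=S+6,\qquad N_0:=\lfloor\e^{-1/S}\rfloor,\qquad N_n:=N_0^{2^n}.
$$

\noindent{\it The scheme.} Set $u_{-1}=v_{-1}:=0$ and $\mathcal C_{-1}:=\I$. Given $u_{n-1}$ in the unit ball of $C^1(\I,X_{s_1})$, we apply Theorem \ref{tame} with $T=-\e\,df(u_{n-1})$ and $N=N_n$. This is allowed for small $\e$. Let $\mathcal C_n:=\mathcal C_{n-1}\cap\mathcal G_{N_n}$, and let $\mathcal U_n$ be the open $2N_n^{-7}$-neighbourhood of $\mathcal C_n$ in $\I$. We shall construct $v_n=v_{n-1}+h_n\in C^2(\mathcal U_n,\Pi_{N_n}X_1)$ such that, on $\mathcal U_n$,
\begin{itemize}
\item[(S1)$_n$] $\Pi_{N_n}F(v_n)=0$, \ $\nn{h_n}_1\le N_n^{-S/4}$, \ $\nn{\partial_\la^2v_n}_1\le CN_n^{25}$;
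\item[(S2)$_n$] $B_n(S)\le N_n^{28+S/5}$, where $B_n(s):=1+\nn{v_n}_s$.
\end{itemize}
We then put $u_n:=u_{n-1}+\psi_nh_n$. Here $0\le\psi_n\le1$ is a smooth function supported in $\mathcal U_n$, equal to $1$ on the $N_n^{-7}$-neighbourhood of $\mathcal C_n$, with $|\psi_n'|\le CN_n^7$. In particular $u_n=v_n$ on $\mathcal U_{n+1}$.

\smallskip
\noindent{\it Iterative step.} Write $N=N_n$. The equation for $h=h_n$ is
\begin{equation}\label{fix}
h=-L_N^{-1}\big(r+Q(h)\big),\qquad r:=\Pi_NF(v_{n-1}),
\end{equation}
where $Q(h):=-\e\Pi_N\big(f(v_{n-1}+h)-f(v_{n-1})-df(v_{n-1})h\big)$. By the first bound in \eqref{eq:tame}, $L_N^{-1}$ has norm at most $CN^7$ on $\Pi_NX_1$. For $n=0$ we have $\nn r_1\le C\e\le CN^{-S}$. For $n\ge1$ we have $r=-\e(\Pi_N-\Pi_{N_{n-1}})f(v_{n-1})$, so
\begin{equation}\label{res}
\nn r_1\le C(s)N^{(1-s)/2}B_{n-1}(s).
\end{equation}
By (S2)$_{n-1}$, in both cases $N^7\nn r_1\le CN^{22-2S/5}$. Hence the right side of \eqref{fix} is a contraction of the ball $\nn h_1\le N^{-S/4}$, and its fixed point satisfies $\nn{h_n}_1\le CN^7\nn r_1$.

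The linearisation of $\Pi_NF$ at $v_n$ still has an inverse of norm at most $CN^7$. Since $\partial_\la D$ and $\partial_\la^2D$ are $O(N^2)$ on $\Pi_NX_1$, the implicit function theorem gives $v_n\in C^2$, $\nn{\partial_\la v_n}_1\le CN^9$ and $\nn{\partial_\la^2v_n}_1\le CN^{25}$. This proves (S1)$_n$.

By \eqref{moser}, $|T|_s\le C(s)N^{1/2}B_{n-1}(s)$. Thus \eqref{fix} and \eqref{eq:tame} yield
$$
\nn{h_n}_s\le C(s)N^{13+s/10}\big(N^{1/2}B_{n-1}(s)+\nn{h_n}_1\nn{h_n}_s\big).
$$
Consequently, for $s\ge S$ and $N_n$ large depending on $s$,
\begin{equation}\label{high}
\nn{h_n}_1\le N_n^{-s/8}\quad\Longrightarrow\quad B_n(s)\le N_n^{14+s/10}B_{n-1}(s).
\end{equation}
With $s=S$ this gives (S2)$_n$.

The components of $\mathcal U_n$ have length at least $N^{-7}$. Taylor's formula with increment $N^{-S/8}$, together with (S1)$_n$ and (S1)$_{n-1}$, gives $\nn{\partial_\la h_n}_1\le CN^{25-S/8}$. So $\psi_nh_n$ has norm at most $CN^{s_1+25-S/8}\le N^{-1}$ in $C^1(\I,X_{s_1})$, and the iteration continues.

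The sequence $u_n$ converges in $C^1(\I,X_{s_1})$ to a map $u_\e$ of norm at most $2/N_0$. On $\mathcal C_\e:=\bigcap_n\mathcal C_n$ we have $F(u_\e)=0$, and $\meas(\I\setminus\mathcal C_\e)\le\sum_nC/\log N_n\le C'/|\log\e|$.

\smallskip
\noindent{\it Regularity.} Let $f\in C^\infty$ and $\la\in\mathcal C_\e$. Suppose that, for some $s\ge S$, we have $\nn{h_n}_1\le N_n^{-s/8}$ for all large $n$. This is true for $s=S$. Then \eqref{high} gives $B_n(s)=O(N_n^{28+s/5})$. By \eqref{res}, $\nn{h_n}_1\le N_n^{22-2s/5}\le N_n^{-s/4}$ for large $n$. Hence the assumption holds with $2s$ in place of $s$. It follows that $u_\e\in C^\infty(\T,H^2(M))$. Elliptic regularity, applied repeatedly to $Au_\e=\e f(u_\e)-\mathcal Du_\e$, gives smoothness in $x$. \qed

\subsection{Analysis on a nilmanifold}

The column vector $\xi=(\xi_0,\dots,\xi_3)$ of the polynomials \eqref{xi} satisfies
$$
\xi(x+x')=\Xi(x)\xi(x'),\qquad
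\Xi:=\begin{pmatrix}1&0&0&0\\ \xi_1&1&0&0\\ \xi_2&-2\xi_1&1&0\\ \xi_3&-3\xi_2&-3\xi_1&1\end{pmatrix}.
$$
The values of $\xi$ span $\R^4$, so $\Xi(x+x')=\Xi(x)\Xi(x')$. Therefore the product
$$
(x,y)(x',y'):=(x+x',\,y+\Xi(x)^{\top}y')
$$
makes $G:=\R^3\times\R^4$ a nilpotent Lie group, with cocompact lattice $\Gamma:=\Z^3\times2\pi\Z^4$. We set $X:=\Gamma\backslash G$. The vector fields $\partial_{x_1},\partial_{x_2},\partial_{x_3}$ and $Z_i:=\sum_{j=0}^3\Xi_{ij}(x)\partial_{y_j}$, $0\le i\le3$, are left-invariant. They form a global frame of $X$.

On $X\times\R^{d'}$ we declare orthonormal the frame
$$
\partial_{x_i},\quad\partial_{w_i},\quad(1+|w|^2)^{-1/2}Z_0,\quad(1+|w|^2)^{1/2}Z_1,\quad Z_2,\quad Z_3.
$$
For $d'=0$ this is a left-invariant metric on $X$. The volume form is $dx\,dy\,dw$, and
$$
\Delta=\Delta_x+\Delta_w+(1+|w|^2)^{-1}Z_0^2+(1+|w|^2)Z_1^2+Z_2^2+Z_3^2.
$$
For $k\ge1$ consider the transform of Weil--Brezin type
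$$
(W_kv)(\f,x,y,w):=(2\pi)^{-2}\sum_{n\in\Z^3}v(\f,x+n,w)\,e^{\ii k\xi(n)\cdot y}.
$$
The right side is $\Gamma$-invariant. The vectors $k\xi(n)\in\Z^4$ are distinct for distinct pairs $(k,n)$. Hence the $W_k$ are $L^2$-isometries with mutually orthogonal ranges. They commute with $\partial_\f,\partial_x,\partial_w$ and with multiplication by functions of $(\f,x,w)$ which are $\Z^3$-periodic in $x$. Moreover $Z_iW_kv=W_k(\ii k\xi_iv)$.

Now let $M$ be any compact manifold with an open subset diffeomorphic to $X\times\R^{d'}$. This includes $X$ and its products. It also includes every manifold of dimension $7+d'\ge15$. Indeed $X$ embeds in a coordinate ball by Whitney's theorem. The normal bundle is stably trivial because $X$ is parallelisable, and it is trivial because its rank exceeds $7$.

We give $M$ a metric which agrees with the one above for $|w|\le1$. We fix $\nu\in2\pi\mathbb N$ and $\kappa\ge3$ so that Hypothesis \ref{speed} holds for all $\la\in\I$. We let $V$ be $\cos(\nu x_3-\kappa\f)$ times a real cut-off in $w$ equal to $1$ for $|w|\le1$. For $\varpi=(\e,m,\la)\in(0,\infty)^2\times\I$ put
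$$
L_\varpi:=\mathcal D-\Delta+m-\e V .
$$
This is a bounded symmetric perturbation of a real diagonal operator, so it is self-adjoint on $\{u\in L^2(\T\times M):L_\varpi u\in L^2\}$. For Schwartz functions $v$ supported in $|w|\le1/2$,
\begin{equation}\label{inter}
L_\varpi W_kv=W_k\mathcal L_kv .
\end{equation}
Let $\mathcal K\subset L^2(\T\times M)$ be the space of functions with $\f$-frequencies in $-1+\kappa\Z$. The orthogonal projector on $\mathcal K$ commutes with $L_\varpi$.

\subsection{Proof of Theorem \ref{counter}}

\begin{lemma}\label{obstruction} {\bf (Obstruction to solvability)}
For each $\varpi$ and each integer $q'\ge1$ there are linearly independent $r_1,\dots,r_{15}\in\mathcal K\cap H^{q'}$ with the following property. For every $R>0$ there is $C$ such that, for $0<\delta\le1$ and $t\in\CC^{15}$,
$$
\|u\|\le R,\quad\Big\|L_\varpi u-\sum_kt_kr_k\Big\|\le R\delta\qquad\Longrightarrow\qquad|t|\le C\delta^{1/3}.
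$$
\end{lemma}

\begin{proof}
Apply Theorem \ref{wave} with $q=3q'$ and $k=1,\dots,15$. Let $r_k$ and $v_k^Z$ be the images under $W_k$ of the functions obtained. By (i), $v_k^Z$ is smooth and $r_k\in H^{q'}$. The $r_k$ are orthogonal, and nonzero by (iii).

Put $r:=\sum t_kr_k$ and $v:=\sum t_kv_k^Z$, with $Z=Z_0/\delta$. If $Z_0$ is large, (iii) and the orthogonality of the ranges of the $W_k$ give $\im\langle r,v\rangle\ge|t|^2/2$. On the other hand
$$
\langle r,v\rangle=\langle r-L_\varpi u,v\rangle+\langle u,L_\varpi v-r\rangle+\langle u,r-L_\varpi u\rangle+\langle u,L_\varpi u\rangle,
$$
and the last term is real. By (ii) and \eqref{inter}, $|t|^2\le C(|t|\delta^{1/2}+|t|\delta^{1/3}+\delta)$.
\end{proof}

To find one forcing term which works for all parameters we count dimensions, as in the theory of prevalence \cite{HSY}.

\begin{lemma}\label{baire}
Let $K\subset(0,\infty)^2\times\I$ be compact and $R>0$. Let $\Sigma$ be the set of $h\in\mathcal K$ such that $L_\varpi u=h$ for some $\varpi\in K$ and some $u$ with $\|u\|\le R$. Then $\Sigma\cap C^\infty$ is closed and nowhere dense in the Fr\'echet space $\mathcal K\cap C^\infty$.
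\end{lemma}

\begin{proof}
By weak compactness, $\Sigma$ is closed in $L^2$. Suppose that $\Sigma\cap C^\infty$ has an interior point $h_0$. By density of smooth functions, $\Sigma\supset h_0+\mathcal B$ for some closed ball $\mathcal B$ centred at $0$ in $\mathcal K\cap H^q$, for some $q\ge1$. Choose $q'$ so that the inclusion $H^{q'}\subset H^q$ is Hilbert--Schmidt. Let $\mathbb P$ be the centred Gaussian measure on $\mathcal K\cap H^q$ with Cameron--Martin space $\mathcal K\cap H^{q'}$. Then $\mathbb P(\mathcal B)>0$.

For $\varpi\in K$ and $0<\delta\le1$ let $\mathcal B(\varpi,\delta)$ be the closed set of $h\in\mathcal B$ such that $L_{\varpi'}u=h_0+h$ for some $\|u\|\le R$ and some $\varpi'\in K$ with $|\varpi'-\varpi|\le\delta^3$. Let $\chi_\delta:=\chi(-\ii\delta\partial_\f)$. For such $h$ and $u$,
$$
L_\varpi\chi_\delta u-(h_0+h)=(L_\varpi-L_{\varpi'})\chi_\delta u+[L_{\varpi'},\chi_\delta]u+(\chi_\delta-1)(h_0+h).
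$$
Each term on the right is $O(\delta)$ in $L^2$. For the first, $L_\varpi-L_{\varpi'}$ contains at most two derivatives, both in $\f$. For the second, only $V$ contributes to the commutator. For the third, $h_0+h$ is bounded in $H^1$.

Subtracting two such relations and using Lemma \ref{obstruction}, we see that if $h$ and $h+\sum t_kr_k$ both lie in $\mathcal B(\varpi,\delta)$, then $|t|\le C(\varpi)\delta^{1/3}$. The $r_k$ belong to the Cameron--Martin space. So a random vector with law $\mathbb P$ can be written as $h'+\sum t_kr_k$, where $t$ is a nondegenerate Gaussian vector in $\CC^{15}=\R^{30}$, independent of $h'$. Therefore
$$
\mathbb P(\mathcal B(\varpi,\delta))\le C'(\varpi)\,\delta^{10},\qquad0<\delta\le1 .
$$
For each integer $j$, the set $K_j:=\{\varpi\in K:C'(\varpi)\le j\}\subset\R^3$ is covered by $O(\delta^{-9})$ balls of radius $\delta^3$ centred in $K_j$. Letting $\delta\to0$, the elements of $\mathcal B$ which arise from a parameter in $K_j$ form a null set. Since $K=\bigcup_jK_j$ we get $\mathbb P(\mathcal B)=0$, a contradiction.
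\end{proof}

\noindent{\it End of the proof of Theorem \ref{counter}.}
By Lemma \ref{baire} and Baire's theorem there is $h\in\mathcal K\cap C^\infty$ such that $L_\varpi u=h$ has no $L^2$ solution, for any $\varpi$. The same is then true of $L_\varpi u=\e h$, which is \eqref{per}. For NLW we use the real function $h+\bar h$. Since $\kappa\ge3$ we have $\bar h\perp\mathcal K$, so the projection on $\mathcal K$ of a solution would solve $L_\varpi u=\e h$.

Finally, suppose that the evolution equation has a solution $u\in L^\infty((0,\infty),L^2(M))$. The equation is affine and $2\pi/\la$-periodic. Hence the averages $n^{-1}\sum_{j=0}^{n-1}u(t+2\pi j/\la)$ are solutions too. Any weak-$*$ limit point is a bounded periodic solution, which we have just excluded. \qed

\section{Proof of Theorem \ref{tame}}\label{sec4}

We use the scales $\ell_{k+1}:=\ell_k^4$. The even integer $\ell_0\ge1024$ is fixed in Lemma \ref{sieve}, and $\e_*$ is chosen afterwards. For $c\in\Z$ and $\ell\ge1$ we set
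$$
B_k(c):=[c-\ell_k,c+\ell_k]\cap\Z,\qquad[u]_{c,\ell}^2:=\sum_l\max(\ell,|l-c|)^{-2b}\|u_l\|^2 .
$$
The entries of $[T,\one_{l>c}]$ connect sites $l,l'$ on opposite sides of the cut. For these, $|l-l'|\ge\langle l'-c\rangle$. Hence Young's inequality gives
\begin{equation}\label{comm}
\|[T,\one_{l>c}]u\|\le|T|_b\,[u]_{c,1}\le\tfrac12[u]_{c,1}.
\end{equation}

\begin{defi} {\bf (Resonant sites, barriers)}
A site $c$ is {\rm $k$-resonant} if $\|L_{B_k(c)}^{-1}\|>\ell_k^4$. It is a {\rm $k$-barrier} if, for every finitely supported sequence $u$ with values in the domain of $A$,
\begin{equation}\label{barrier}
[u]_{c,1}\le\ell_k^6\,\|\one_{B_k(c)}Lu\|+\ell_k^{b/2}\,[u]_{c,\ell_k}.
\end{equation}
\end{defi}

\subsection{Initialisation}

\begin{lemma}\label{init}
If $\ell_0^4(2\ell_0)^b\e_*\le1$, every site which is not $0$-resonant is a $0$-barrier.
\end{lemma}

\begin{proof}
Let $B=B_0(c)$. For $l\in B$ and $l'\notin B$ we have $|l'-c|\le2\ell_0|l-l'|$. Hence $\|\one_BT\one_{B^c}u\|\le(2\ell_0)^b\e_*[u]_{c,\ell_0}$. Since $L_B\one_Bu=\one_BLu-\one_BT\one_{B^c}u$, we obtain
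$$
[u]_{c,1}\le\|\one_Bu\|+[u]_{c,\ell_0}\le\ell_0^4\|\one_BLu\|+2[u]_{c,\ell_0}.
$$
This implies \eqref{barrier}.
\end{proof}

\subsection{Inductive step}

\begin{lemma}\label{step} {\bf (Multiscale)}
Let $c_{-16}<\dots<c_0<\dots<c_{16}$ be $k$-barriers with $c_{i+1}-c_i\ge\ell_k^3$ and $|c_i-c_0|\le\ell_{k+1}/2$. If $c_0$ is not $(k+1)$-resonant, then it is a $(k+1)$-barrier.
\end{lemma}

\begin{proof}
Write $\ell=\ell_k$ and $B=B_{k+1}(c_0)$. Let $J_i:=(c_{-i},c_i]$ for $1\le i\le16$, let $J_{17}:=B$, and put
$$
x_i:=\|\one_{J_i}u\|,\qquad y:=\|\one_BLu\|,\qquad z:=[u]_{c_0,\ell^4}.
$$
If $0\le i\le16$ and $l\notin J_{i+1}$, then $|l-c_{\pm i}|\ge\max(\ell^4,|l-c_0|)/\ell$. Therefore
\begin{equation}\label{weights}
[u]_{c_0,1}\le x_1+\ell^bz,\qquad[u]_{c_{\pm i},\ell}\le\ell^{-b}x_{i+1}+\ell^bz .
\end{equation}
We have $L_B\one_{J_i}u=\one_{J_i}Lu+\one_B[T,\one_{J_i}]u$. Applying \eqref{comm} and \eqref{barrier} at $c_{\pm i}$, and then \eqref{weights}, we get for $1\le i\le16$
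$$
x_i\le\ell^{16}\big(y+\ell^6y+\ell^{-b/2}x_{i+1}+\ell^{3b/2}z\big)\le2\ell^{22}y+\ell^{-b/4}x_{i+1}+\ell^{7b/4}z .
$$
We iterate sixteen times and use $x_{17}\le\ell^{4b}z$. This gives
$$
[u]_{c_0,1}\le4\ell^{22}y+(2\ell^{7b/4}+1+\ell^b)z\le\ell^{24}y+\ell^{2b}z,
$$
which is \eqref{barrier} at the scale $\ell^4$.
\end{proof}

\begin{defi} {\bf (Good blocks)}
An integer $R\ge\ell_0^2$ is {\rm good} for $\la$ if there are at most $R/2$ pairs $(c,k)$ such that $c\in[2R,3R)$, $\ell_k\le\sqrt R$ and $c$ is $k$-resonant.
\end{defi}

\begin{lemma}\label{count}
If $R$ is good and $\ell_k\le\sqrt R$, then $[2R,3R)$ contains at least $R/4$ sites which are $k$-barriers.
\end{lemma}

\begin{proof}
Let $j<k$. Divide $[2R,3R)$ into at most $4R/\ell_{j+1}$ intervals of length at most $\ell_{j+1}/2$. In each of them, discard the first $16\ell_j^3$ and the last $16\ell_j^3$ of the $j$-barriers. At most $128R/\ell_j$ sites are discarded. By Lemma \ref{step}, each remaining $j$-barrier is either $(j+1)$-resonant or a $(j+1)$-barrier. Starting from Lemma \ref{init}, the number of $k$-barriers is thus at least $R-R/2-\sum_j128R/\ell_j\ge R/4$.
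\end{proof}

\subsection{Measure estimates}

Let $B$ be finite. The eigenvalues $e_i(\la)$ of $L_B(\la)$, in increasing order, are Lipschitz functions. For almost every $\la$ we have $e_i'=\langle\partial_\la L_B\psi,\psi\rangle$ for some normalised eigenvector $\psi$. Note that $\la\partial_\la D=p(D-A)$. Hence, if $|e_i|\le\min(m,1)/4$ and $\e_*$ is small,
$$
\la e_i'=p\langle(e_i-T-A)\psi,\psi\rangle+\la\langle\partial_\la T\psi,\psi\rangle\le-\tfrac12\langle A\psi,\psi\rangle .
$$
Moreover $\|D\psi\|\le1$ and $A+|D_l|\ge|\la l|^p$. Therefore
\begin{equation}\label{mono}
|e_i|\le\tfrac14\min(m,1)\quad\Longrightarrow\quad\la e_i'\le-\tfrac12\max\Big(m,\ \min_{l\in B}|\la l|^p-1\Big).
\end{equation}
In particular each eigenvalue crosses this window at most once. For $B=[-N,N]$, Hypothesis \ref{weyl} shows that at most $CN^3$ eigenvalues ever enter it. So
\begin{equation}\label{global}
\meas\{\la\in\I:\|L_N^{-1}\|>N^4/2\}\le C/N .
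\end{equation}

From now on $R$ is large, $c\in[2R,3R)$ and $\ell_k\le\sqrt R$, so that $B_k(c)\subset[R,4R]$. Let
$$
\mathcal R_{k,c}:=\{\la\in\I:\|L_{B_k(c)}^{-1}\|>\ell_k^4/2\}.
$$
Put $\mathtt n(\theta):=\#\{j:|\mu_j-\theta^p|\le1\}$ for $\theta\in[R\min\I,4R\max\I]$, and $\mathtt n(\theta):=0$ otherwise. At most $CR^p$ eigenvalues contribute, each on a set of length at most $CR^{1-p}$. Hence
\begin{equation}\label{meann}
\int\mathtt n(\theta)\,d\theta\le CR .
\end{equation}

\begin{lemma}\label{wegner}
For every interval $I\subset\I$ of length $|I|\ge R^{-p}$,
$$
\meas(I\cap\mathcal R_{k,c})\le\frac{C|I|}{\ell_k}+\sum_{l\in B_k(c)}\meas\{\la\in I:\mathtt n(\la l)>\ell_k^2\},
$$
with $C$ independent of $\ell_0$, provided $\ell_0$ is large.
\end{lemma}

\begin{proof}
Let $B=B_k(c)$. Divide $I$ into at most $C|I|R^p$ intervals, so short that $\|L_B(\la)-D_B(\la_*)\|\le1/2$ for $\la,\la_*$ in the same interval. Suppose that one of them contains a point $\la_*$ with $\mathtt n(\la_*l)\le\ell_k^2$ for all $l\in B$. Then $D_B(\la_*)$ has at most $3\ell_k^3$ eigenvalues in $[-1,1]$. So at most $3\ell_k^3$ of the functions $e_i$ take a value of modulus less than $2\ell_k^{-4}$ on this interval. By \eqref{mono}, each does so on a set of measure at most $C\ell_k^{-4}R^{-p}$. These intervals give the first term. The other intervals are covered by the sets in the sum.
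\end{proof}

Let $\Lambda=2^J$ be large, and let $R\ge\Lambda^2$ be a power of $2$. We count separately the resonances at small and at large scales:
$$
\mathcal X_R:=\frac1R\sum_{c\in[2R,3R)}\ \sum_{\ell_k\le\Lambda}\one_{\mathcal R_{k,c}},\qquad
\mathcal Y_R:=\frac1R\sum_{c\in[2R,3R)}\ \sum_{\Lambda<\ell_k\le\sqrt R}\one_{\mathcal R_{k,c}} .
$$
Let $\mathcal P_R$ be the partition of $\I$ into $R^p/\Lambda$ equal intervals.

\begin{lemma}\label{sieve}
One can fix $\ell_0$ so that the following holds. We have $\int_\I\mathcal Y_R\le C/\Lambda$. Moreover $\int_I\mathcal X_R\le|I|/8$ for all $I\in\mathcal P_R$, except for a family of intervals of total length at most $C/\Lambda$.
\end{lemma}

\begin{proof}
Within this proof, $C$ is independent of $\ell_0$. Let $g_t:=\sum_{\ell_k\ge t}\ell_k\one_{\{\mathtt n>\ell_k^2\}}$ and $g:=g_{\ell_0}$. By \eqref{meann} and $g\le2\sqrt{\mathtt n}$,
$$
\|g_t\|_{L^1}\le CR/t,\qquad\|g\|_{L^2}^2\le CR .
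$$
Summing the estimate of Lemma \ref{wegner} over $c$ and $k$ we get
\begin{equation}\label{intX}
\int_I\mathcal X_R\le\frac{C|I|}{\ell_0}+\frac3R\sum_{l=R}^{4R}\int_Ig(\la l)\,d\la .
\end{equation}
The same computation, with $I=\I$ and $g_\Lambda$ in place of $g$, gives the bound for $\mathcal Y_R$.

For the last term of \eqref{intX} we use a variance estimate of large sieve type. Let $\varrho=|\I|\Lambda R^{-p}$ be the length of the intervals of $\mathcal P_R$. Put
$$
\eta:=4R\varrho,\qquad\tilde g:=g*(2\eta)^{-1}\one_{[-\eta,\eta]},\qquad G(\la):=\sum_{l\in\Z}\tilde g(\la l).
$$
For any $\la_*\in I\in\mathcal P_R$, the sum in \eqref{intX} is at most $8\varrho\,G(\la_*)$. Since $\tilde g$ is Lipschitz with compact support, Poisson's formula applies. With $\hat g(\tau):=\int g(\theta)e^{-\ii\tau\theta}d\theta$ it gives
$$
\big|G(\la)-\la^{-1}\|g\|_{L^1}\big|\le C\sum_{j\ne0}\min\Big(1,\frac1{\eta|j|}\Big)\,|\hat g(2\pi j/\la)| .
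$$
By Plancherel's theorem, $\la\mapsto\hat g(2\pi j/\la)$ has norm at most $C|j|^{-1/2}\|g\|_{L^2}$ in $L^2(\I)$. So the left side has norm at most $C\eta^{-1/2}R^{1/2}\le C\varrho^{-1/2}$. It therefore exceeds $R/\ell_0$ only on a set of measure at most $C\ell_0^2/(\varrho R^2)\le C\ell_0^2/\Lambda$, where we used $p\le2$.

If $I$ is not contained in this set, we choose $\la_*\in I$ outside it. Then \eqref{intX} gives $\int_I\mathcal X_R\le C|I|/\ell_0$. It remains to fix $\ell_0\ge8C$.
\end{proof}

\begin{lemma}\label{trials} {\bf (Existence of a good block)}
Let $j\in\{1,\dots,19\}$ and let $N$ be large. For all $\la\in\I$ outside a set of measure at most $C/\log N$, there is $R\in[N^{j/20},N^{(j+1)/20}/4]$ which is good for every parameter within distance $2N^{-7}$ of $\la$.
\end{lemma}

\begin{proof}
Take $\Lambda=2^J\in[(\log N)^2,2(\log N)^2)$. Let $R_1\in[N^{j/20},2N^{j/20})$ be a power of $2$, and let $R_{i+1}:=\Lambda^6R_i$. For large $N$, the numbers $R_1,\dots,R_{J+1}$ lie in the required range. The partitions $\mathcal P_{R_i}$ are nested.

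Let $E_i$ be the union of those intervals of $\mathcal P_{R_{i+1}}$ on which $\mathcal X_{R_i}>1/4$ everywhere. By Lemma \ref{sieve}, $E_i$ fills at most half of each non-exceptional interval of $\mathcal P_{R_i}$. Since $E_1\cap\dots\cap E_{i-1}$ is a union of intervals of $\mathcal P_{R_i}$,
$$
\meas(E_1\cap\dots\cap E_i)\le\tfrac12\meas(E_1\cap\dots\cap E_{i-1})+C/\Lambda .
$$
Thus $E_1\cap\dots\cap E_J$ has measure $O(1/\Lambda)$. We remove this set and the sets $\{\mathcal Y_{R_i}>1/4\}$, $i\le J$. The total measure removed is $O(J/\Lambda)\le C/\log N$.

For each remaining $\la$ there are $R=R_i$ and $\la'$ such that
$$
|\la'-\la|\le C\Lambda^{-5}R^{-p},\qquad\mathcal X_R(\la')\le1/4,\qquad\mathcal Y_R(\la)\le1/4 .
$$
Let $|\la''-\la|\le2N^{-7}$ and $B=B_k(c)$. If $\ell_k\le\Lambda$, then $\|L_B(\la'')-L_B(\la')\|\le C\Lambda^{-5}\le\ell_k^{-4}$. If $\Lambda<\ell_k\le\sqrt R$, then $\|L_B(\la'')-L_B(\la)\|\le CN^{-5}\le\ell_k^{-4}$. Hence each pair $(c,k)$ which is resonant at $\la''$ is counted in $\mathcal X_R(\la')$ or in $\mathcal Y_R(\la)$. So $R$ is good for $\la''$.
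\end{proof}

\subsection{Tame estimates}

The reflection $l\mapsto-l$, combined for $p=1$ with the exchange of the two components, preserves our hypotheses. We remove from $\I$ the set in \eqref{global} and the sets of Lemma \ref{trials}, $j=1,\dots,19$, both for $L$ and for its reflection. Let $\mathcal G_N$ be the closure of what remains.

Let $\dist(\la,\mathcal G_N)<2N^{-7}$; the case of equality then follows by continuity, applied to the truncation of $T$ to $|l|\le2N$. We have $\|L_N^{-1}\|\le N^4$. Let $u=L_N^{-1}h$, extended by zero, and fix $s\ge1$. We may assume that $N$ is large depending on $s$, since otherwise \eqref{us} below follows from the $L^2$ bound.

Let $R\in[N^{1/20},N/4]$ be good, and let $\ell=\ell_k$ be the largest scale not exceeding $\sqrt R$. Then $\ell>R^{1/8}$, so
$$
\ell^6\le N^3,\qquad\ell^{-b/2}\le N^{-b/320}=N^{-5}.
$$
By Lemma \ref{count} there are $k$-barriers $c_0<\dots<c_s$ in $[2R,3R)$ with gaps at least $R/(8s)\ge2\ell$. Put $x_i:=\|\one_{l>c_i}u\|$. Fix $i<s$, and write $c=c_{i+1}$, $u'=\one_{l>c_i}u$ and $u''=u-u'$. Because of the gap between $c_i$ and $c$,
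$$
\|[T,\one_{l>c}]u''\|+\|\one_{B_k(c)}Tu''\|\le C(s)R^{-s}|T|_s\|u\| .
$$
On $B_k(c)$ we have $Lu'=h-Tu''$. Thus \eqref{comm} and \eqref{barrier} give
$$
\|[T,\one_{l>c}]u'\|\le\ell^6\|\one_{B_k(c)}(h-Tu'')\|+\ell^{-b/2}x_i .
$$
Since $L_N\one_{l>c}u=\one_{l>c}h+\Pi_N[T,\one_{l>c}]u$, we conclude that
$$
x_{i+1}\le N^{-1}x_i+C(s)N^7R^{-s}\big(\|h\|_s+|T|_s\|u\|\big).
$$
Iterating, and using $x_0\le\|u\|\le N^4\|h\|$, we obtain
\begin{equation}\label{tail}
\|\one_{l>3R}u\|\le C(s)N^{11}R^{-s}\big(\|h\|_s+|T|_s\|h\|_0\big).
\end{equation}

Let $R^{(1)}<\dots<R^{(19)}$ be the good integers given by Lemma \ref{trials}. If $3R^{(j)}<l\le3R^{(j+1)}$, or if $j=19$ and $3R^{(19)}<l\le N$, then $l\le N^{1/10}R^{(j)}$. On these sites we use \eqref{tail}. If $0\le l\le3R^{(1)}$, then $l\le N^{1/10}$ and we use the $L^2$ bound. Negative $l$ are treated by reflection. Hence
\begin{equation}\label{us}
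\|u\|_s\le C(s)N^{11+s/10}\big(\|h\|_s+|T|_s\|h\|_0\big).
\end{equation}
Finally, $Au=h-(D-A)u-\Pi_NTu$. Here $D-A$ is diagonal and $O(N^2)$, and $\|Tu\|_s\le C(s)(\|u\|_s+|T|_s\|u\|_0)$. Both bounds in \eqref{eq:tame} follow. \qed

\section{Proof of Theorem \ref{wave}}\label{sec5}

We carry out a WKB construction along the curve $\xi_2=\xi_3=0$, that is $x_2=x_1^2$, $x_3=2x_1^3$. All the parameters are fixed, and the constants may depend on them. We write $\Omega:=\kappa\la$.

\subsection{The Bloch band and the transversal modes}

We introduce a constant $\alpha$, two functions $\gamma,g$ of a real variable $\sigma$, and constants $\iota,\gamma_0$:
$$
\begin{array}{c|ccccc}
&\alpha&\gamma&g&\iota&\gamma_0\\ \hline
\text{NLS}&\nu^2&\Omega/(2\nu)&\Omega\sigma-\gamma^2&0&0\\
\text{NLW}&\nu^2-\Omega^2&\Omega^2\sigma/\nu&\alpha\Omega^2\sigma^2/\nu^2&2&k\Omega/\sqrt\alpha
\end{array}
$$
For $n\in\Z+1/\kappa$, the operator $\mathcal D$ acts on $e^{-\ii n\kappa\f}$ as multiplication by $d_n=\Omega n$ (NLS) or $d_n=-\Omega^2n^2$ (NLW). Put $\zeta:=\nu\sigma-\gamma$ and $P:=\zeta+\nu n=\nu(n+\sigma)-\gamma$. Expanding the square, in both cases
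\begin{equation}\label{square}
P^2+d_n=\alpha(n+\sigma)^2-g(\sigma),\qquad g'=2\alpha\gamma/\nu .
\end{equation}
On $\ell^2(\Z+1/\kappa)$ consider
$$
(\mathsf H(\sigma)a)_n:=\alpha(n+\sigma)^2a_n-\tfrac\e2(a_{n+1}+a_{n-1}).
$$
Since $\alpha,\e>0$, its lowest eigenvalue $E(\sigma)$ is simple, with a positive normalised eigenvector $\phi(\sigma)$, by the Perron--Frobenius theorem. Replacing $\sigma$ by $\sigma+1$ amounts to a shift of $n$. Hence $E$ is smooth and $1$-periodic, and it is uniformly separated from the rest of the spectrum.

In Fourier series, $\mathsf H(\sigma)$ is a Mathieu operator on the circle. By elliptic regularity and periodicity, $\phi$ and its $\sigma$-derivatives decay rapidly in $n+\sigma$, uniformly in $\sigma$. For the same reason the inverse of $\mathsf H-E$ on $\phi^\perp$, and its $\sigma$-derivatives, preserve such decay.

The function $E-\alpha\sigma^2$ is an infimum of affine functions, so $E''\le2\alpha$. Since $E'$ vanishes somewhere in each interval of length one, $|E'|\le2\alpha$. By Hypothesis \ref{speed}, for large $\sigma$,
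\begin{equation}\label{vel}
\mathfrak v:=\langle P\phi,\phi\rangle=\frac{\nu E'}{2\alpha}-\gamma=-\frac\nu{2\alpha}(g-E)'
\qquad\text{satisfies}\qquad-\mathfrak v\asymp\gamma>0 .
\end{equation}

For large $z:=x_3$ we use the coordinates $Y=(Y_1,Y_2,Y')\in\R^{2+d'}$ defined by
$$
\rho:=(z/2)^{-1/6},\qquad x_1=\rho^{-2}+\rho Y_1,\qquad x_2=\rho^{-4}+\rho Y_2,\qquad w=\rho Y' .
$$
Then $d\rho/dz=-\rho^7/12$, and $\partial_{x_3}$ becomes
$$
\mathcal Z:=\partial_z-\frac\rho3\partial_{Y_2}-\frac{\rho^3}6\partial_{Y_1}+\frac{\rho^6}{12}Y\cdot\partial_Y .
$$
Moreover
$$
\xi_2=-2\rho^{-1}Y_1+\rho Y_2-\rho^2Y_1^2,\qquad\xi_3=-3\rho^{-1}Y_2+3Y_1^2-3\rho^2Y_1Y_2+\rho^3Y_1^3,
$$
so that
\begin{equation}\label{Uexp}
U=\rho^{-4}+\rho^{-2}(4Y_1^2+9Y_2^2+|Y'|^2)+\rho^{-1}(2Y_1-18Y_1^2Y_2)+(1-4Y_1Y_2+9Y_1^4)+O(\rho).
\end{equation}
The remainder and its derivatives grow at most polynomially in $Y$. Accordingly we define the symmetric operators
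\begin{align*}
K_0&:=-\Delta_Y+k^2(4Y_1^2+9Y_2^2+|Y'|^2),\\
K_1&:=k^2(2Y_1-18Y_1^2Y_2)-\tfrac{2\ii}3\gamma_0\partial_{Y_2},\qquad K_2:=k^2(1-4Y_1Y_2+9Y_1^4).
\end{align*}
Let $\Phi_0$ be the normalised ground state of the harmonic oscillator $K_0$, with eigenvalue $e_0$. The inverse of $K_0-e_0$ on $\Phi_0^\perp$ acts continuously on Schwartz functions. Since $K_1\Phi_0$ is odd, we may set
\begin{gather*}
\Phi_1:=-(K_0-e_0)^{-1}K_1\Phi_0,\qquad e_2:=\langle K_1\Phi_1+K_2\Phi_0,\Phi_0\rangle\in\R,\\
\Phi_2:=-(K_0-e_0)^{-1}\big(K_1\Phi_1+(K_2-e_2)\Phi_0\big),\qquad\Phi:=\Phi_0+\rho\Phi_1+\rho^2\Phi_2 .
\end{gather*}
Then
\begin{equation}\label{trans}
\mathsf K:=\rho^{-2}(K_0-e_0)+\rho^{-1}K_1+K_2-e_2\qquad\text{satisfies}\qquad\mathsf K\Phi=O(\rho).
\end{equation}

\subsection{Initialisation}

Let $S^j$ be the class of smooth functions of $z$, defined for large $z$, whose $i$-th derivative is $O(\rho^{j+(2+\iota)i})$ for every $i\ge0$. Note that $\rho^j\in S^j$. By \eqref{vel} we can define $\sigma=\sigma(z)\to+\infty$ by the eikonal equation
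\begin{equation}\label{eik}
g(\sigma)-E(\sigma)=k^2\rho^{-4}+e_0\rho^{-2}+e_2+m .
\end{equation}
Then $\sigma\asymp\rho^{\iota-4}$ and $-\mathfrak v\asymp\rho^{-\iota}$. The $z$-derivative of the right side of \eqref{eik} belongs to $S^2$. Differentiating \eqref{eik} repeatedly we find
\begin{equation}\label{symbols}
\sigma',\ \zeta'\in S^{2+\iota},\qquad1/\mathfrak v\in S^\iota,\qquad\gamma-\gamma_0\rho^{-2}\in S^0 .
\end{equation}
For NLW the last property holds because \eqref{eik} gives $\gamma^2=\gamma_0^2\rho^{-4}(1+S^2)$.

Let $\mathcal S^j$ be the class of amplitudes $a=(a_n(z,Y))_{n\in\Z+1/\kappa}$ such that
$$
\sup_{n,Y}\,(1+|n+\sigma|+|Y|)^{i_1}\,|\nabla_Y^{i_2}\partial_z^ia_n|=O(\rho^{j+(2+\iota)i})\qquad\text{for all }i,i_1,i_2\ge0 .
$$
We use the same notation for amplitudes without the variable $Y$. For an operator, $O(\rho^i)$ now means that it maps $\mathcal S^j$ into $\mathcal S^{j+i}$ for all $j$. By \eqref{symbols}, $\phi(\sigma(z))\in\mathcal S^0$, and both $\mathsf H-E$ and its inverse on $\phi^\perp$ are $O(1)$. Also
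$$
P=-\gamma_0\rho^{-2}+O(1)=O(\rho^{-\iota}),\qquad\partial_z=O(\rho^{2+\iota}),\qquad\mathcal Z=O(\rho).
$$

We look for $v$ in the form
\begin{equation}\label{ansatz}
v=\exp\Big(\ii\int^z(\zeta+\beta)\Big)\sum_{n\in\Z+1/\kappa}a_n(z,Y)\,e^{\ii n(\nu z-\kappa\f)},
\end{equation}
with a complex valued $\beta\in S^{1+\iota}$. Its $\f$-frequencies lie in $-1+\kappa\Z$. The function $\mathcal L_kv$ has the same form, with amplitude
$$
(\mathcal A_\beta a)_n:=\big((P+\beta-\ii\mathcal Z)^2+d_n-\rho^{-2}\Delta_Y+k^2U+m\big)a_n-\tfrac\e2(a_{n+1}+a_{n-1}).
$$
We have
$$
(P-\ii\mathcal Z)^2=P^2-2\ii P\mathcal Z-\ii\zeta'-\mathcal Z^2=P^2-\tfrac{2\ii}3\gamma_0\rho^{-1}\partial_{Y_2}+O(\rho),
$$
and the terms containing $\beta$ are $O(\rho)$. Hence \eqref{square}, \eqref{Uexp} and \eqref{eik} give
\begin{equation}\label{normal}
\mathcal A_\beta=(\mathsf H-E)+\mathsf K+O(\rho).
\end{equation}
Furthermore, for $j\ge1$ and $\tilde\beta\in S^{j+\iota}$,
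\begin{equation}\label{phase}
\mathcal A_{\beta+\tilde\beta}=\mathcal A_\beta+2\tilde\beta P+O(\rho^{j+1}).
\end{equation}
By \eqref{trans} and \eqref{normal}, $\mathcal A_0(\phi\Phi)\in\mathcal S^1$.

\subsection{Iterative step}

\begin{lemma}\label{wkb}
For every $j\ge1$ there are $\beta\in S^{1+\iota}$ and $a\in\phi\Phi_0+\mathcal S^1$ such that $\mathcal A_\beta a\in\mathcal S^j$.
\end{lemma}

\begin{proof}
The case $j=1$ has just been proved. Assume that $\mathcal A_\beta a\in\mathcal S^j$. Write $\mathcal A_\beta a=r_0\Phi_0+r_\perp$, where $r_0$ does not depend on $Y$ and $r_\perp$ is orthogonal to $\Phi_0$ in $L^2(dY)$. Put
$$
\tilde\beta:=-\frac{\langle r_0,\phi\rangle}{2\mathfrak v}\in S^{j+\iota}.
$$
Then $r_0+2\tilde\beta P\phi\in\mathcal S^j$ is orthogonal to $\phi$, so we may define
$$
c:=-(\mathsf H-E)^{-1}(r_0+2\tilde\beta P\phi),\qquad\tilde a:=c\,\Phi-\rho^2(K_0-e_0)^{-1}r_\perp\in\mathcal S^j .
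$$
By \eqref{trans}, \eqref{normal} and \eqref{phase}, modulo $\mathcal S^{j+1}$,
$$
\mathcal A_{\beta+\tilde\beta}(a+\tilde a)\equiv r_0\Phi_0+r_\perp+2\tilde\beta P\phi\,\Phi_0+(\mathsf H-E)c\,\Phi_0-r_\perp=0 .
$$
This proves the statement for $j+1$.
\end{proof}

\subsection{The flux}

Take $a,\beta$ from Lemma \ref{wkb}, with $j\ge7$ to be chosen large. We multiply $a$ by $\chi(\rho|Y'|)=\chi(|w|)$. This changes $a$ by an element of $\bigcap_i\mathcal S^i$, so the conclusion of the lemma is unaffected. We define $v$ by \eqref{ansatz}, multiplied by a smooth function of $z$ which vanishes for $z\le z_0$ and equals $1$ for $z\ge z_0+1$, with $z_0$ large. Then $v$ is smooth and each $v^Z$ is a Schwartz function.

It remains to control the exponential in \eqref{ansatz}, since $\beta$ is complex. Integrating over the slice $x_3=z$ with respect to $d\f\,dx_1\,dx_2\,dw$, we set
$$
\mathcal M(z):=\int|v|^2,\qquad\mathcal J(z):=\im\int\bar v\,\partial_{x_3}v .
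$$
The operator $\mathcal L_k+\partial_{x_3}^2$ is symmetric on each slice. Hence
\begin{equation}\label{flux}
\mathcal J'(z)=-\im\int\bar v\,r .
\end{equation}
For large $z$, the amplitude of $\partial_{x_3}v$ is $\ii(P+\beta-\ii\mathcal Z)a$, and $a$ has norm $1+O(\rho)$ in $\ell^2\otimes L^2(dY)$. By \eqref{vel},
$$
\mathcal J=\big(\mathfrak v+O(\rho^{1-\iota})\big)\mathcal M,\qquad\text{so}\qquad-\mathcal J\asymp\rho^{-\iota}\mathcal M>0 .
$$
By \eqref{flux} and Lemma \ref{wkb}, $|\mathcal J'|\le C\rho^j\mathcal M\le Cz^{-7/6}|\mathcal J|$. Since $z^{-7/6}$ is integrable, $\mathcal J$ has a finite negative limit. We normalise $v$ so that this limit is $-1$. Then $\mathcal M\asymp\rho^\iota$, and so
\begin{equation}\label{size}
\int|v|^2\le C,\qquad\int|\partial_{x_3}v|^2\le C\rho^{-\iota}\le Cz^{1/3},\qquad\int|r|^2\le C\rho^{2j}.
\end{equation}

Each derivative in $(\f,x,w)$, and each multiplication by a coordinate $x_i$, acts on amplitudes as an operator which is $O(\rho^{-6})$. Thus (i) holds if $j$ is large in terms of $q$.

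The first bound in (ii) follows from \eqref{size}. For the second, we write
$$
\mathcal L_kv^Z-r=(\chi(z/Z)-1)\,r-2Z^{-1}\chi'(z/Z)\,\partial_{x_3}v-Z^{-2}\chi''(z/Z)\,v .
$$
By (i) and \eqref{size}, the three terms have norms $O(Z^{-1})$, $O(Z^{-1/3})$ and $O(Z^{-3/2})$.

Finally, $\mathcal J$ vanishes for $z\le z_0$ and $\mathcal J'$ is integrable. So \eqref{flux} gives
$$
\im\langle r,v^Z\rangle=-\int\chi(z/Z)\,\mathcal J'(z)\,dz\longrightarrow1\qquad\text{as }Z\to\infty,
$$
which is (iii). \qed

\end{document}
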